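\documentclass[10pt,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\cost}{cost}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}

\title[Smooth pseudo-circle attractors]{A family of smooth pseudo-circle attractors with all rotation numbers}
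\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a continuous one-parameter family of $C^\infty$ diffeomorphisms of the annulus whose global attractors are pseudo-circles. The attractors move continuously in the Hausdorff metric, and their prime ends rotation numbers take all possible values. Whenever the rotation number is irrational, the attractor is minimal and uniquely ergodic. In particular, Handel's smooth minimal pseudo-circle attractor exists for every irrational rotation number, including the Diophantine ones. The proof rests on an approximation by conjugation scheme that converges in the $C^\infty$ topology without any arithmetic assumption.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the pseudo-circle is an attractor of smooth surface diffeomorphisms with every rotation number, and that one continuous family of $C^\infty$ diffeomorphisms passes through all of these rotation numbers.

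Bing's pseudo-circle \cite{Bing} is a circle-like continuum that separates the plane and is hereditarily indecomposable, so it contains no arc. Handel \cite{Handel} made it a minimal set of a $C^\infty$ diffeomorphism, and showed that it can be an attractor. Related examples were given by Herman \cite{Herman}, Ch\'eritat \cite{Cheritat}, and B\'eguin, Crovisier and J\"ager \cite{BCJ}. All of them use fast approximation in the spirit of Anosov and Katok \cite{AK}, and the rotation number is the limit of a very rapidly converging sequence of rationals. Quantitative versions of this method reach every Liouville number \cite{FS}, but they depend on the Liouville property. We know of no earlier smooth example with a Diophantine rotation number. Even for homeomorphisms, Boro\'nski, Fory\'s-Krawiec and Oprocha \cite{BFO} record as open the question of which rotation numbers a minimal pseudo-circle can have.

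Our first result removes the arithmetic restriction. Let $\T=\R/\Z$, $\A=\T\times[-2,2]$ and $R_\alpha(x,y)=(x+\alpha,y)$.

\begin{thm}\label{thm:single}
For every $\alpha\in\R$ there are a $C^\infty$ diffeomorphism $f$ of $\A$, which is a $C^\infty$ limit of smooth conjugates of $R_\alpha$, and an essential $f$-invariant pseudo-circle $\Lambda\subset\Int\A$ such that:
\begin{enumerate}[(a)]
\item the restriction of $f$ to $\A\setminus\Lambda$ is smoothly conjugate to the restriction of $R_\alpha$ to $\A\setminus(\T\times\{0\})$;
\item for a suitable lift of $f$, every point of $\Lambda$ has rotation number $\alpha$;
\item if $\alpha$ is irrational, then $f|_\Lambda$ is minimal and uniquely ergodic.
\end{enumerate}
\end{thm}

\begin{cor}
Every irrational number is the rotation number of a minimal homeomorphism of the pseudo-circle.
\end{cor}

A second source of pseudo-circle attractors is inverse limits of circle maps, used by Boro\'nski and Oprocha in \cite{BO}. Answering a question of Boro\'nski, \v Cin\v c and Liu \cite{BCL}, \v Cin\v c and Oprocha \cite{CO} obtained in this way a continuous family of annular homeomorphisms with pseudo-circle attractors whose outer prime ends rotation numbers fill $[0,1/2]$. Those attractors have positive entropy, which prevents the maps from being smooth (see Remark~\ref{rem:sharp}). A smooth family has to be built differently. It also cannot avoid Diophantine numbers, since its rotation number varies continuously.

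\begin{defn}
A compact invariant set $\Lambda\subset\Int\A$ is the \emph{global attractor} of a homeomorphism $F$ of $\A$ if, for every compact $K\subset\Int\A$ and every neighbourhood $U$ of $\Lambda$, we have $F^n(K)\subset U$ for all large $n$.
\end{defn}

\begin{thm}\label{thm:family}
There are a continuous non-decreasing surjection $\alpha\colon[0,1]\to[0,1]$ and a family $\{F_t\}_{t\in[0,1]}$ of $C^\infty$ diffeomorphisms of $\A$, isotopic to the identity and continuous in the $C^\infty$ topology, with the following properties.
\begin{enumerate}[(a)]
\item The global attractor of $F_t$ is an essential pseudo-circle $\Lambda_t$.
\item The map $t\mapsto\Lambda_t$ is continuous in the Hausdorff metric.
\item The rotation set of $\Lambda_t$ is the single number $\alpha(t)$, and both prime ends rotation numbers of $\Lambda_t$ equal $\alpha(t)$ modulo $1$.
\item If $\alpha(t)$ is irrational, then $F_t|_{\Lambda_t}$ is minimal and has a unique invariant probability measure. The basin of this measure is all of $\Int\A$.
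\end{enumerate}
\end{thm}

We obtain our maps as limits of $h_nR_\alpha h_n^{-1}$. In the classical scheme, passing from $h_n$ to $h_{n+1}$ changes this map very little because $\alpha$ is extremely close to a rational. Here the change is small because $h_n$ has been prepared for it. On certain vertical strips, which we call stations, $h_n$ contracts one of three vertical vector fields very strongly. A shear along that field becomes $C^r$-small after conjugation by $h_n$, even if it oscillates rapidly. We arrange the next step so that it needs only a bounded number of shears, and we place one in each station.

Three difficulties have to be overcome. The same three fields must suffice to build the next stations, and this is achieved by a vector field that contains small copies of its successors. The annuli must be folded at a macroscopic scale, although the only horizontal moves available are tiny. Finally, stations are useless very near a rational number, so the family has to pass continuously between our scheme and the classical one.

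Several ingredients come from earlier work. Compactly supported vector fields that are rescaled by conjugation were used to produce large effects from small perturbations by Berger, Gourmelon and Helfter \cite{BGH}. The flattening of such fields at the ends of an interval goes back to M\"uller and Tsuboi \cite{Tsuboi}. Identity \eqref{eq:cycle} below is a form of the familiar displacement trick, see e.g.\ \cite{BIP}. Crooking along a slanted foliation appears in \cite{BCJ}, and quarter turns appear in \cite{FS}. Closest in technique is the recent work of Wang, Yu and Zhou \cite{WYZ}. They construct mixing pseudo-rotations, for a class of Liouville numbers, by distributing the factors of a conjugacy over columns so that common factors cancel.

Section~\ref{sec:pre} fixes notation and gives a criterion for recognising the pseudo-circle. Section~\ref{sec:single} proves Theorem~\ref{thm:single} by a construction that treats all $\alpha$ at once. Section~\ref{sec:family} assembles the resulting maps into a path and proves Theorem~\ref{thm:family}.

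\section{Preliminaries}\label{sec:pre}

Put $B=\T\times[-1,1]$ and $D_c(x,y)=(x,cy)$. We identify maps of the cylinder $\T\times\R$ with their lifts, and write $gh$ for $g\circ h$. The flow of a vector field $W$ is $W^t$, and $|\cdot|_r$ is the $C^r$ norm. The letters $C$ and $C_r$ denote constants that may change from line to line. Continuity of a family of smooth maps refers to the $C^\infty$ topology on compact sets.

Let $\Sg$ be the set of $C^\infty$ diffeomorphisms $g$ of $\T\times\R$ for which there is $\lambda(g)\ge1$ with
\[
g^{-1}(x,y)=(x,\lambda(g)y)\qquad\text{whenever }|y|\ge1 .
\]
This is a semigroup, $\lambda$ is multiplicative, and $g(B)\subset B$ for $g\in\Sg$. When $\alpha$ is understood we write
\[
\partial g=gR_\alpha g^{-1}R_\alpha^{-1}.
\]
The map $\partial g$ is the identity outside $B$, and
\begin{equation}\label{eq:next}
(hg)R_\alpha(hg)^{-1}=(h\,\partial g\,h^{-1})\circ(hR_\alpha h^{-1}).
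\end{equation}

For a smooth embedding $h$ of $B$, let $\|h\|_r$ be $2$ plus the supremum of the derivatives of orders $1,\dots,r$ of $h$ on $B$ and of $h^{-1}$ on $h(B)$. Suppose that $g(B)\subset B$, and that $E$ is a diffeomorphism supported in $\Int B$ with $|E-\id|_r\le1$. The chain rule and the mean value theorem give
\begin{equation}\label{eq:norms}
\log\|hg\|_r\le C_r(\log\|h\|_r+\log\|g\|_r),\qquad
|hEh^{-1}-\id|_r\le\|h\|_{r+1}^{C_r}|E-\id|_r .
\end{equation}

Fix $\eta=10^{-2}$ and $\kappa=10^{-4}$. Let $u_0\colon(-3/4,3/4)\to\R$ be an odd diffeomorphism with $u_0(y)=y$ for $|y|\le1/2$ and $u_0(y)=\exp\exp(1/(3/4-y))$ near $3/4$. Let $u_1(y)=\eta u_0(y/\eta)$. For $i=0,1$ put
\[
Z_i=\frac1{u_i'}\,\partial_y,\qquad X_i=-u_iZ_i .
\]
The functions $1/u_i'$ and $u_i/u_i'$ are flat at the ends of their domain, so these fields extend by zero to smooth fields on $\R$. We have $Z_i=\partial_y$ and $X_i=-y\partial_y$ on $[-1/2,1/2]$ if $i=0$, and on $[-\eta/2,\eta/2]$ if $i=1$. The fields $Z_1,X_1$ are supported in $(-\eta,\eta)$. Computing in the coordinate $u_i$ gives
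\begin{equation}\label{eq:eigen}
(X_i^t)_*Z_i=\exp(-t)Z_i .
\end{equation}
Fix a smooth function $\phi$ supported in $(-1,1)$, with $|\phi|\le1$ and $\phi(y)=y$ for $|y|\le1/2$. We use the shears
\[
V[W,\psi](x,y)=\bigl(x,W^{\psi(x)}(y)\bigr),\qquad H[c](x,y)=(x+c\phi(y),y),
\]
and abbreviate $V[Z_i,\psi]$ to $V_i[\psi]$. We call $\psi$ the \emph{profile} of the shear.

The first part of the next definition follows \cite{KTT}.

\begin{defn}
A continuous map $\Phi$ into a metric space is \emph{$\eps$-crooked} if, for every path $\omega$ in its domain, parametrised by $[0,1]$, there are $s\le t$ with
\[
\dist(\Phi\omega(s),\Phi\omega(1))\le\eps,\qquad \dist(\Phi\omega(t),\Phi\omega(0))\le\eps .
\]
For $h\in\Sg$, let $\wid(h,\delta)$ be the supremum of $\diam h(J\times[-1,1])$ over arcs $J$ of length at most $\delta$. We call $h\in\Sg$ an \emph{$\eps$-crooked chart} if $\wid(h,0)\le\eps$ and the map $x\mapsto h(x,0)$ is $\eps$-crooked.
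\end{defn}

For every $\eps>0$ there is an $\eps$-crooked self-map of $[0,1]$ fixing $0$ and $1$ \cite[Proposition 3.5]{LM}. Smooth such a map and precompose it with a periodic bump function. This gives, for each $k\ge1$, a smooth $1/k$-crooked surjection $\xi^k\colon\T\to[0,1]$ that vanishes on $[0,1/2]$. Choose $k(n)\le n$ tending to infinity so slowly that $\xi_n:=\xi^{k(n)}$ satisfies $|\xi_n|_{k(n)}\le n$ for all large $n$. Then $|\xi_n|_r\le C_rn$.

\begin{lem}\label{lem:crook}
Let $g,h\in\Sg$ and let $q\ge2k$ be an integer. Suppose that on $B$ the first coordinate of $g(x,y)$ is within $1/k$ of $x+\xi^k(qx)$. Then $hg$ is a $\wid(h,4/k)$-crooked chart.
\end{lem}

\begin{proof}
We claim that the circle map $\Phi(x)=x+\xi^k(qx)$ is $2/k$-crooked. A path in $\R$ visits the points between its ends in their natural order, so it is enough to test straight segments. On a segment of length at most $2/q$ we use the crookedness of $\xi^k$, with an extra error $2/q$. A longer segment begins and ends with disjoint segments of length $1/q$, and each of these has $1/q$-dense image in $\T$. This proves the claim.

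Hence the first coordinate of $g(\cdot,0)$ is $4/k$-crooked. Moreover, $g$ sends each vertical segment of $B$ into a strip of width $2/k$. Applying $h$ finishes the proof.
\end{proof}

By Fearnley's theorem \cite{Fearnley}, every hereditarily indecomposable circle-like plane continuum that separates the plane is a pseudo-circle.

\begin{lem}\label{lem:pc}
Let $h_n\in\Sg$ and $h_{n+1}\in h_n\Sg$. Suppose that for every $\eps>0$ some $h_n$ is an $\eps$-crooked chart. Then $\Lambda=\bigcap_nh_n(B)$ is an essential pseudo-circle, and its complement has two components.
\end{lem}

\begin{proof}
The essential annuli $h_n(B)$ are nested. So $\Lambda$ is a continuum that separates the ends of the cylinder, and its complementary components are the increasing unions $\bigcup_nh_n(\{\pm y>1\})$. Let $h=h_n$ be an $\eps$-crooked chart and let $\chi$ be the first coordinate of $h^{-1}$. Then $\chi$ maps $\Lambda$ onto $\T$ with fibres of diameter at most $\eps$. Thus $\Lambda$ is circle-like.

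Suppose that $K_1,K_2\subset\Lambda$ are intersecting continua, and that there are points $z_1\in K_1\setminus K_2$ and $z_2\in K_2\setminus K_1$. Take $\eps$ with $3\eps<\min(\dist(z_1,K_2),\dist(z_2,K_1))$. There is a path $\omega$ in $\T$ from $\chi(z_1)$ to $\chi(z_2)$ with $\omega[0,1/2]\subset\chi(K_1)$ and $\omega[1/2,1]\subset\chi(K_2)$. Crookedness gives $s\le t$ such that $h(\omega(s),0)$ is within $2\eps$ of $z_2$ and $h(\omega(t),0)$ is within $2\eps$ of $z_1$. If $s\le1/2$, the first point is within $\eps$ of $K_1$. Otherwise the second point is within $\eps$ of $K_2$. Both are impossible, so $\Lambda$ is hereditarily indecomposable.
\end{proof}

At rational rotation numbers we shall use the classical construction.

\begin{lem}\label{lem:rational}
For every rational $a$ there is a continuous path $\{\Theta_{a,s}\}_{s\ge0}$ in $\Sg$, commuting with $R_a$ and starting at the identity, such that for all integers $j\ge0$:
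\begin{enumerate}[(i)]
\item $\Theta_{a,s}\in\Theta_{a,j}\Sg$ for $s\ge j$, and $\lambda(\Theta_{a,j+1})\ge2\lambda(\Theta_{a,j})$;
\item $\Theta_{a,j+1}$ is a $1/(j+1)$-crooked chart.
\end{enumerate}
\end{lem}

\begin{proof}
Given $\Theta_{a,j}$, choose $c\le1/2$ and $k$ with $\wid(\Theta_{a,j}D_c,4/k)\le1/(j+1)$. Let $q\ge2k$ be a multiple of the denominator of $a$, and put
\[
\Theta_{a,j+1}=\Theta_{a,j}D_c\,H[4]\,V_0[\tfrac14\xi^k(q\,\cdot)]\,D_{1/(4k)} .
\]
On $B$, the product of the last three factors has first coordinate $x+\xi^k(qx)+y/k$. Lemma~\ref{lem:crook} gives (ii). For $j<s<j+1$, interpolate the parameters of the four new factors linearly.
\end{proof}

We fix these paths once and for all, and write $\mathcal P_a=\bigcap_j\Theta_{a,j}(B)$. This is an $R_a$-invariant pseudo-circle.

\section{Proof of Theorem~\ref{thm:single}}\label{sec:single}

Throughout this section $n\ge n_0$, where $n_0$ is a sufficiently large absolute constant. Fix a smooth non-decreasing function $\rho$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. We first describe paths of diffeomorphisms of $\R$ that can go far while their short increments remain simple.

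\begin{defn}
A \emph{track} is a sequence of pairs $(W_j,c_j)_{j\ge0}$, where $|c_j|\le1$ and the $W_j$ belong to a finite list of compactly supported fields on $\R$. It defines the path
\[
\Gamma(t)=W_j^{c_j\rho(t-j)}\,W_{j-1}^{c_{j-1}}\cdots W_0^{c_0},\qquad t\in[j,j+1].
\]
A \emph{loop} is given by finitely many arcs $J_i\subset\T$ with disjoint interiors, tracks $\Gamma_i$, and smooth \emph{time functions} $t_i\colon\T\to[0,\infty)$ vanishing outside $J_i$. It is the map $P$ with $P(\theta)=\Gamma_i(t_i(\theta))$ on $J_i$ and $P(\theta)=\id$ elsewhere.
\end{defn}

\begin{obs}\label{obs:inc}
Suppose that $|t_i|_r\le C_rK$ for all $i$ and $r$, where $K\ge1$. Then there are smooth functions $\vartheta_W\colon\T\to\R$, one for each field in the list, with $|\vartheta_W^{(r)}|\le C_rK^r$ for $r\ge1$ and
\begin{equation}\label{eq:inc}
P(\theta')P(\theta)^{-1}=\prod_WW^{\vartheta_W(\theta')-\vartheta_W(\theta)}
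\end{equation}
whenever $C_1K|\theta'-\theta|<1/3$.
\end{obs}

Indeed, let $\vartheta_W(\theta)$ be the sum of the terms $c_j\rho(t_i(\theta)-j)$ over all tracks $i$ and all indices $j$ of that track with $W_j=W$. Between $\theta$ and $\theta'$ every $t_i$ varies by less than $1/3$, so at most one of these terms changes. Thus at most one factor in \eqref{eq:inc} is non-trivial, and it is the correct one.

We now define the third vector field. Let $\kappa_l(y)=\kappa(y+2l)$ for $l=0,1,2$. These maps send $[-1,1]$ onto three adjacent intervals that fill $[-\kappa,5\kappa]$. Put $\mathcal KW=-(\kappa_2)_*W$ and
\[
\Xi_n=\sum_{j\ge0}\frac{n!}{(n+j+1)!}\,\mathcal K^j\bigl((\kappa_0)_*X_0+(\kappa_1)_*X_1\bigr).
\]
The operator $\mathcal K$ is bounded in each $C^r$ norm. Hence the series converges, $|\Xi_n|_r\le C_r/n$, and $\Xi_n$ is supported in $[-\kappa,5\kappa]$. With the notation $X_{0,n}=X_0$, $X_{1,n}=X_1$ and $X_{2,n}=-\Xi_n$, we have
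\begin{equation}\label{eq:ladder}
\Xi_{n-1}=\frac1n\sum_{l=0}^2(\kappa_l)_*X_{l,n}.
\end{equation}
Let $G_n$ be the time-one map of $\Xi_n$, and let $Z_{2,n}=(G_n)_*Z_1$. These fields are supported in $(-\eta,\eta)$ and are bounded in every $C^r$ norm, uniformly in $n$. When the level $n$ is understood we write $Z_2$ for $Z_{2,n}$ and $V_2[\psi]$ for the corresponding shear.

Consider the three \emph{cycles}
\[
\Pi_l=Z_1^{-2l\kappa}\;Z_{2,n-1}^{-6\kappa}\;Z_1^{(6+2l)\kappa},\qquad l=0,1,2 .
\]
The rightmost factor translates $[-\kappa,\kappa]$ into $[5\kappa,11\kappa]$, where $G_{n-1}$ is the identity. The middle factor is $G_{n-1}Z_1^{-6\kappa}G_{n-1}^{-1}$. So \eqref{eq:ladder} gives
\begin{equation}\label{eq:cycle}
\Pi_l(\kappa y)=\kappa X_{l,n}^{1/n}(y)\qquad\text{for }|y|\le1 .
\end{equation}
We define three tracks, each cycle contributing its three factors. The tracks $\Gamma_0$ and $\Gamma_1$ repeat $\Pi_0$ and $\Pi_1$, respectively. The track $\Gamma_2$ first performs $\Pi_2$ exactly $n$ times and then repeats $\Pi_1$. All three use only the fields $Z_1$ and $Z_{2,n-1}$. By \eqref{eq:cycle}, for integers $j\ge n$ and $|y|\le1$ we have $\Gamma_i(3j)(\kappa y)=\kappa\sigma_i(y)$, where
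\begin{equation}\label{eq:sigma}
\sigma_0=X_0^{j/n},\qquad\sigma_1=X_1^{j/n},\qquad\sigma_2=X_1^{(j-n)/n}G_n^{-1}.
\end{equation}
In this way the fields of level $n-1$ generate contractions for the fields of level $n$.

\begin{defn}
Let $d=4\cdot11\cdot100\cdot402$. For $1\le j\le d$, the $j$-th \emph{cell} is $J_j=[(j-1)/(2d),\,j/(2d)]$, and its \emph{type} is the residue $i\in\{0,1,2,3\}$ of $j$ modulo $4$. Fix a smooth bump function $\varrho\colon\R\to[0,1]$ supported in $(0,1)$ and equal to $1$ on $[1/4,3/4]$. For $L\ge0$, let $P_{n,L}$ be the loop that uses, on each cell $J_j$ of type $i\le2$, the track $\Gamma_i$ with time function $L\varrho(2d\theta-j+1)$. For an integer $q\ge1$ put
\[
b_{n,q,L}(x,y)=\bigl(x,P_{n,L}(qx)(\kappa y)\bigr).
\]
A \emph{station} of type $i$ is the set of $x$ for which $qx$ lies in the middle half of a given cell of type $i$.
\end{defn}

\begin{lem}\label{lem:b}
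The map $b=b_{n,q,L}$ belongs to $\Sg$, $\lambda(b)=1/\kappa$, and the following hold.
\begin{enumerate}[(i)]
\item $\log\|b\|_r\le C_r(1+L+\log q)$.
\item Each fibre map of $b$ sends $[-1,1]$ into $[-\eta/4,\eta/4]$ and has derivative at most $2\kappa$ on $[-\eta/2,\eta/2]$.
\item Let $L\ge3n$, let $\psi$ be supported in a station of type $i\le2$, and let $\eps=\exp(-L/(3n))|\psi|_r$. Then $|bV_i[\psi]b^{-1}-\id|_r\le C_r\eps(1+\eps)^r$.
\item Over the stations of type $3$ we have $b=D_\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
A composition of at most $L+1$ diffeomorphisms from a $C^\infty$-bounded family has derivatives of order at most $r$ bounded by $C_r^{L+1}$. Locally, $b$ is such a composition in the variable $y$, followed by one shear whose profile has $C^r$ norm at most $C_r(q(L+1))^r$. This proves (i), and (iv) holds by definition.

On $[-1,1]$ each fibre map has the form $y\mapsto\Pi(\kappa\sigma(y))$, where $\Pi$ is an unfinished cycle and $\sigma$ is either as in \eqref{eq:sigma}, with $j\ge0$ when $i\le1$, or equals $\Xi_n^{-t}$ with $0\le t\le1$. The maps $\sigma$ preserve $[-1,1]$, and their derivatives on $[-\eta/2,\eta/2]$ are at most $1+O(1/n)$. The maps $\Pi$ send $[-\kappa,\kappa]$ into $[-\kappa,11\kappa]$ with derivative $1+O(1/n)$. This proves (ii).

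Over a station, $\Pi$ and $\sigma=\sigma_i$ do not depend on $x$, and $j=\lfloor L/3\rfloor$. By \eqref{eq:eigen}, the field $(\sigma_i)_*Z_i$ equals $\exp(-t)Z_0$ or $\exp(-t)Z_1$, with $t\ge L/(3n)-2$. The remaining map $y\mapsto\Pi(\kappa y)$ and its inverse range in a $C^\infty$-bounded family. This proves (iii).
\end{proof}

The next lemma shows that a shear along a long, almost horizontal foliation is a bounded product of the shears at our disposal.

\begin{lem}\label{lem:turn}
Let $0<\gamma<1$, let $M\ge1$ be an integer, and put $A=100(M+2)$ and $S=H[\gamma A]D_{1/A}$. Let $i\in\{1,2\}$, $v_0\in[0,1)$ and $\mathcal J\subset\{0,\dots,M\}$, and let
\[
W(v)=\sum_{j\in\mathcal J}Z_i(v-v_0-j).
\]
Let $\psi$ be smooth and $\gamma$-periodic, with $|\psi|\le1$. Then $SV[W,\psi]S^{-1}$ is a product of $100$ blocks $\Phi^{-1}V_i[\tilde\psi]\Phi$, where each $\Phi$ is a product of five maps of the form $H[-\gamma]$ or $V_0[\,\cdot\,]$.

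All profiles are $\gamma$-periodic, bounded by $1$, and have $C^r$ norm at most $C_r(A/\gamma)^r(1+|\psi|_r)$. They depend continuously on $(\gamma,\psi)$, and $\tilde\psi=0$ if $\psi=0$.
\end{lem}

\begin{proof}
Rescale the first coordinate so that $\gamma=1$. Then $S(u,v)=(u+v,v/A)$ for $|v|\le A/2$. A fixed partition of unity splits $\psi$ into $100$ functions, each supported in a set $(c-\eta,c+\eta)+\Z$. The corresponding shears commute, so we treat one such function and call it $\psi$ again.

The map $SV[W,\psi]S^{-1}$ is the time-one map of a field supported in the integer translates of the disjoint parallelograms
\[
\{S(c-j+u',\,v_0+j+v'):\ |u'|,|v'|\le\eta\},\qquad j\in\mathcal J .
\]
In the coordinates $(u',v')$ this field is $\psi(c+u')Z_i(v')\partial_{v'}$. Move the origin horizontally to $c+v_0$. The point with coordinates $(u',v')$ in the $j$-th parallelogram is then $(u'+v',(v_0+j+v')/A)$. Put $z=(v_0+j-u')/A$, so that $|z|\le\eta$.

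Fix a smooth $1$-periodic function $\varphi$ with $|\varphi|\le1$ and $\varphi(x)=x$ for $|x|\le1/4$. Apply successively $V_0[-\varphi/A]$, $H[-1]$, $V_0[\varphi]$ and $H[-1]$. All points involved stay where these shears are linear, and the successive images are
\[
(u'+v',z),\qquad(u'+v'-z,z),\qquad(u'+v'-z,u'+v'),\qquad(-z,u'+v').
\]
The final first coordinate $x=-z$ determines $u'=Ax+v_0+j=\varphi(Ax+v_0)$. Using a fixed cut-off, choose a $1$-periodic profile $\omega$ equal to $-\varphi(Ax+v_0)$ for $|x|\le\eta$. Then $V_0[\omega]$ takes our point to $(-z,v')$.

Let $\Phi$ be the product of these five maps. It carries our field to $\tilde\psi(x)Z_i(y)\partial_y$. Here $\tilde\psi$ is the $1$-periodic function that equals $\psi(c+Ax+v_0+j)$ where $|Ax+v_0+j|\le\eta$ and $j\in\mathcal J$, and vanishes off the integer translates of these intervals. The remaining assertions follow from the formulas.
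\end{proof}

We come to the main step. Suppose that $\alpha$ and the integers $p$ and $q\ge1$ satisfy
\begin{equation}\label{eq:active}
\beta:=q\alpha-p\ne0,\qquad\ell:=\log(1/|\beta|)\ge n^4,\qquad q\le|\beta|^{-3}.
\end{equation}
Let $N,m_0,p_0,M$ be integers such that, with $\gamma=|\beta|/(qN)$,
\begin{equation}\label{eq:choice}
\begin{gathered}
\exp(\ell^{3/2})<N<2\exp(\ell^{3/2}),\qquad1/\gamma<M<2/\gamma,\\
1\le m_0\le N^3,\qquad0<|m_0\beta-p_0|<N^{-3}.
\end{gathered}
\end{equation}
For irrational $\alpha$ such integers exist by Dirichlet's theorem, and \eqref{eq:choice} remains true for nearby $\alpha$. Put
\[
q'=qNm_0,\qquad\beta'=N(m_0\beta-p_0),\qquad\ell'=\log(1/|\beta'|).
\]
Then $q'\alpha-\beta'\in\Z$, $|\beta'|<N^{-2}$ and $q'\le N^5$. So $\ell'\ge2\ell^{3/2}$, and the new data satisfy \eqref{eq:active} at level $n+1$.

\begin{prop}\label{prop:step}
Let $b=b_{n,q,\ell^2}$ and $b'=b_{n+1,q',\ell'^2}$. There are two isotopies $\{g^\tau\}_{\tau\in[0,1]}$ in $\Sg$ from the identity to a map $g$, called the \emph{vertical} and the \emph{crooking} version. They are continuous in $(\alpha,\tau)$ as long as the integers above are kept fixed, and they have the following properties.
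\begin{enumerate}[(a)]
\item For all $\tau$, the map $\partial g^\tau$ changes the first coordinate by at most $2/N$, and
\[
|b\,\partial g^\tau\,b^{-1}-\id|_r\le C_r\exp(-\tfrac23\ell^{3/2}).
\]
\item We have $\lambda(g)\ge2$. On $B$ we have $g=e_*b'$, where $e_*$ is an embedding of $B$ into $B$ with $\log\|e_*\|_r\le C_r\ell^{3/2}$.
\item In the vertical version $g$ preserves the first coordinate. Its fibre maps send $[-1,1]$ into $[-\eta/2,\eta/2]$ and have derivative at most $1/2$ on $[-\eta/2,\eta/2]$.
\item In the crooking version, on $B$ the first coordinate of $g(x,y)$ is within $1/k(n)$ of $x+\xi_n(q'x)$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in the plane. Put
\[
T=R_{1/q},\qquad\delta=\beta/q,\qquad s=\beta'/\beta,\qquad\hat q=q'-qs=qNp_0/\beta .
\]
Then $R_\alpha=T^pR_\delta$ and $|\delta|=N\gamma$. Moreover $\hat q\gamma\in\Z$ and $\hat q/q\equiv-s\pmod1$.

\smallskip
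\emph{Step 1: the model.} In the vertical version let $S=\id$, $P=P_{n+1,\ell'^2}$ and $\zeta=0$.

In the crooking version let $S$ be as in Lemma~\ref{lem:turn}, and note that $\gamma A\le300$. The loop $P$ again equals $P_{n+1,\ell'^2}$ on $[0,1/2]$. On $[1/2,1]$ we add the time function $400\xi_n/\gamma$ and the track $(W_j,1/400)_{j\ge0}$, where
\[
W_j(v)=\sum_{i=0}^MZ_1\bigl(v-i-j_0/400\bigr)
\]
and $j_0\in\{0,\dots,399\}$ is the residue of $j$ modulo $400$. For $j\le400M$ the field $W_j$ equals $\partial_v$ on $j/400+[-\eta/2,\eta/2]$. By induction on $j$, the track moves $[-\kappa,\kappa]$ by rigid translations. Thus for $\theta\in[1/2,1]$ and $|v|\le\kappa$ we have $P(\theta)(v)=v+\zeta(\theta)$, where
\[
\zeta=\frac1{400}\sum_{j\ge0}\rho(400\xi_n/\gamma-j),\qquad|\zeta-\xi_n/\gamma|\le1 .
\]
Note that $\zeta$ vanishes on $[0,1/2]$.

In both versions $P$ uses at most $402$ fields, and they are uniformly bounded in every $C^r$ norm. Observation~\ref{obs:inc} applies with $K=\ell'^2+n/\gamma$. As $n\to\infty$, the numbers $q$, $n$ and $1/|\beta|$ are $N^{o(1)}$, while $1/\gamma=N^{1+o(1)}$. Also $|\beta'|<N^{-2}$ and $|\beta'|\ell'^{2r}\le C_r|\beta'|^{1/2}$. Therefore
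\begin{equation}\label{eq:small}
q|s|K=o(1),\qquad|s|K^r\le N^{C_r}.
\end{equation}
These bounds hold however small $\beta'$ is.

For $\omega\in\R$ let $\Omega_\omega(u,v)=(u,P(\omega u)(\kappa v))$, and put $\hat g=S\Omega_{\hat q}$. The map $\hat g$ commutes with $R_\gamma$, hence with $R_\delta$. It need not commute with $T$, and we now correct this.

\smallskip
\emph{Step 2: the defect is a bounded product.} The map $S$ commutes with all horizontal translations. So \eqref{eq:inc} and \eqref{eq:small} give
\[
T\hat gT^{-1}\hat g^{-1}=\prod_WS\,V[W,\psi_W]\,S^{-1},\qquad\psi_W(u)=\vartheta_W(\hat qu+s)-\vartheta_W(\hat qu).
\]
The profiles $\psi_W$ are $\gamma$-periodic, with $|\psi_W|=o(1)$ and $|\psi_W|_r\le C_r|s|K^{r+1}|\hat q|^r\le N^{C_r}$. In the vertical version the two factors are shears along $Z_1$ and $Z_{2,n}$. In the crooking version we apply Lemma~\ref{lem:turn} to each factor, which gives at most $d/4$ shears in total. After inserting identity factors we obtain
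\begin{equation}\label{eq:word}
T\hat gT^{-1}\hat g^{-1}=Y_d\cdots Y_1 .
\end{equation}
Here $Y_j=V_i[\psi_j]$ if the $j$-th cell has type $i\le2$, where $\psi_j$ is $\gamma$-periodic, $|\psi_j|\le1$ and $|\psi_j|_r\le N^{C_r}$. If the cell has type $3$, then $Y_j=H[c_j]$ with $|c_j|\le\gamma$. Every $Y_j$ commutes with $R_\delta$.

\smallskip
\emph{Step 3: distributing the factors.} Let $\rho_j(x)=\rho(2dqx-j+1)$. According to the type of the cell, put
\[
Q_j=V_i[-\rho_j\psi_j]\qquad\text{or}\qquad Q_j(x,y)=(x-c_j\rho_j(x)\phi(y),y).
\]
Since $q\gamma\le1/N$, this is a diffeomorphism of the plane. Let $\mathcal C_j=(q^{-1}J_j)\times\R$. Then $Q_j$ is the identity to the left of the middle third of the strip $\mathcal C_j$, and it equals $Y_j^{-1}$ to the right of that middle third. Put $U_j=\hat g^{-1}Y_1^{-1}\cdots Y_{j-1}^{-1}$, and define
\[
g^{-1}=U_jQ_j\quad\text{on }\mathcal C_j,\qquad g^{-1}=U_{d+1}\quad\text{on }[1/(2q),1/q]\times\R .
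\]
Adjacent formulas agree near their common boundary. By \eqref{eq:word} we have $U_{d+1}=TU_1T^{-1}$, so this map extends to a local diffeomorphism of the plane commuting with $T$. For $|y|\ge1$ it is $(x,y)\mapsto(x,\lambda y)$, where $\lambda$ is $1/\kappa$ or $A/\kappa$. It is therefore proper, hence a covering of the plane, hence a diffeomorphism. This defines $g\in\Sg$.

\smallskip
\emph{Step 4: proof of (a) for $g$.} Since $g$ commutes with $T$, we have $g^{-1}\partial g=R_\delta g^{-1}R_\delta^{-1}$. The maps $U_j$ commute with $R_\delta$, and $|\delta|$ is much smaller than the width of $\mathcal C_j$. So on $\mathcal C_j$
\[
R_\delta g^{-1}R_\delta^{-1}=U_jQ_jE_j,\qquad E_j=Q_j^{-1}R_\delta Q_jR_\delta^{-1}.
\]
The diffeomorphism $E_j$ is supported in the middle half of $\mathcal C_j$, so it preserves $\mathcal C_j$. It follows that $\partial g=E_j$ on $\mathcal C_j$. In the same way, $\partial g=\id$ on $[1/(2q),1/q]\times\R$. Thus $\partial g$ is supported over the stations of $b$.

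If the type is $i\le2$, then $E_j=V_i[(\rho_j-\rho_j(\cdot-\delta))\psi_j]$. Since $n\le\ell^{1/4}$, Lemma~\ref{lem:b}(iii) applies with
\[
\eps\le\exp(-\ell^{7/4}/3)N^{C_r}\le C_r\exp(-\ell^{3/2}).
\]
If the type is $3$, then $E_j$ changes the first coordinate by at most $2\gamma\le2/N$, and
\[
|E_j-\id|_r\le C_r\gamma q^r\le C_r\exp(3r\ell-\ell^{3/2}).
\]
Over this station $b=D_\kappa$. This proves (a) for $g$.

\smallskip
\emph{Step 5: proof of (b), (c) and (d).} Let $\Psi=g(S\Omega_{q'})^{-1}$. This map commutes with $T$ and is the identity outside $B$. On $\mathcal C_j$,
\begin{equation}\label{eq:Psi}
\Psi^{-1}=S\,\bigl(\Omega_{q'}\Omega_{\hat q}^{-1}\bigr)\,S^{-1}\,Y_1^{-1}\cdots Y_{j-1}^{-1}Q_j .
\end{equation}
On $[1/(2q),1/q]\times\R$ the same formula holds with all $d$ factors $Y_j^{-1}$ and no $Q_j$.

In \eqref{eq:Psi} the map $\Omega_{q'}\Omega_{\hat q}^{-1}$ is evaluated only at points $(u,v)$ with $|u|\le C$. There $|q'u-\hat qu|\le Cq|s|$. By \eqref{eq:inc}, this map is a product of shears along the fields $W$, with profiles
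\[
\vartheta_W(q'u)-\vartheta_W(\hat qu)=u\int_{\hat q}^{q'}\vartheta_W'(\omega u)\,d\omega .
\]
By \eqref{eq:small}, these profiles are $o(1)$ and have $C^r$ norm at most $N^{C_r}$ on $|u|\le C$. So \eqref{eq:Psi} is a bounded product of maps whose derivatives, and those of their inverses, are at most $N^{C_r}$. Hence $\log\|\Psi\|_r\le C_r\ell^{3/2}$. The same formula shows that $\Psi$ changes the first coordinate by at most $C\gamma$.

By Step 1, on $B$ we have $g=\Psi S\Omega_{q'}=e_*b'$, where
\[
e_*(u,v)=\Psi S\bigl(u,v+\zeta(q'u)\bigr).
\]
Since $|\zeta|_r\le N^{C_r}$ and $0\le\zeta\le M+1$, this gives (b). In the crooking version, the first coordinate of $g(x,y)$ on $B$ is
\[
x+\gamma\zeta(q'x)+O(\gamma)=x+\xi_n(q'x)+O(\gamma),
\]
which gives (d). In the vertical version, $\Psi$ is locally a bounded product of vertical shears whose profiles are $o(1)$. Its fibre maps are then $C^1$-close to the identity, and (c) follows from Lemma~\ref{lem:b}(ii).

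\smallskip
\emph{Step 6: the isotopy.} We deform $g$ to the identity in three stages. First multiply all time functions of $P$ by a factor that decreases from $1$ to $0$. Steps 2--4 apply throughout, with the same bounds.

At the end of this stage $\hat g=SD_\kappa$ commutes with $T$, and the right-hand side of \eqref{eq:word} consists of blocks $\Phi^{-1}\circ\id\circ\Phi$ and identity factors. Now multiply all remaining profiles and all numbers $c_j$ by a factor that decreases from $1$ to $0$. Identity \eqref{eq:word} remains true, so Steps 3 and 4 still apply.

We arrive at $g=SD_\kappa$. Finally, deform this map to the identity through maps $H[c]D_{c'}$ with $0<c'\le1$. These commute with $R_\alpha$. Continuity in $(\alpha,\tau)$ follows from the formulas.
\end{proof}

We now organise the steps in a finitely branching tree that covers all $\alpha\in[0,1]$. Its root is the interval $[0,1]$ with the constant family $h_\alpha=\id$. The children of the root have depth $n_0$.

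\begin{defn}
A \emph{node} of depth $n$ consists of a non-degenerate compact interval $I\subset[0,1]$ with rational endpoints, a continuous family $\{h_\alpha\}_{\alpha\in I}$ in $\Sg$, and a continuous function $\ell\ge n^4$ on $I$. It is of one of two kinds.
\begin{itemize}
\item An \emph{active} node has integers $p,q$ such that \eqref{eq:active} holds on $I$, and $h_\alpha=e_\alpha b_{n,q,\ell^2}$ on $B$ for a continuous family of embeddings $e_\alpha$ of $B$.
\item A node \emph{resonant at} a rational $a$ has $\ell$ constant and $h_\alpha=e_\alpha\Theta_{a,j}$, where $j$ is a fixed integer, $e_\alpha\in\Sg$, and each $h_\alpha$ is a $1/n$-crooked chart.
\end{itemize}
\end{defn}

We usually drop the index $\alpha$, and mark the data of a child with a prime. Every child will have $h'=hg$ with $\lambda(g)\ge2$, and will come with an isotopy $g^\tau$ in $\Sg$ from the identity to $g$, continuous in $(\alpha,\tau)$. We put
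\[
\cost_r=\sup_\tau|h\,\partial g^\tau\,h^{-1}-\id|_r .
\]
Children of a node of depth $n$ are produced by three moves. Each has $\ell'\ge\ell^{3/2}$.

\smallskip
\emph{Move 1: from an active node to an active node.} Near an irrational point of $I$, use either version of Proposition~\ref{prop:step}. Then $e'=he_*$.

\smallskip
\emph{Move 2: from a node resonant at $a=p/q$ to an active node.} Take $p/q$ in lowest terms. For $\alpha\ne a$ put $\beta'=q\alpha-p$, $\ell'=\log(1/|\beta'|)$, $g=b_{n+1,q,\ell'^2}$ and $e'=h$. The isotopy first runs through $D_c$ for $1\ge c\ge\kappa$, and then through $b_{n+1,q,L}$ for $0\le L\le\ell'^2$. We require that \eqref{eq:active} hold at level $n+1$, and that
\begin{equation}\label{eq:move2}
\ell'\ge\ell^{3/2},\qquad\cost_n\le\exp(-\ell^3),\qquad\log\|h\|_n\le\ell',\qquad\wid(h,|\beta'|)\le2/n .
\end{equation}
By \eqref{eq:inc}, $|\partial g^\tau-\id|_r=O(|\beta'|\ell'^{2r+2})$ as $\alpha\to a$. The family $h_\alpha$ is compact and $\wid(h,0)\le1/n$. So all the requirements hold when $\alpha\ne a$ is close enough to $a$.

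\smallskip
\emph{Move 3: to a node resonant at $a\in I$.} The parent is either active or resonant at the same $a$. In the first case we write $h=h\Theta_{a,0}$, so in both cases $h$ has the form $\tilde e\,\Theta_{a,j}$ with $\tilde e\in\Sg$. By uniform continuity there is $j'>j$ such that $h'=\tilde e\,\Theta_{a,j'}$ is a $1/(n+1)$-crooked chart for all $\alpha\in I$. Put $\ell'=\max_I\ell^{3/2}$ and use the isotopy $\Theta_{a,j}^{-1}\Theta_{a,s}$, $j\le s\le j'$. It commutes with $R_a$, so the cost vanishes at $\alpha=a$. We use this move only on a neighbourhood of $a$ so small that $\cost_n\le\exp(-\ell^3)$, and that Move 2 can be applied to the new node at every $\alpha\neq a$ in that neighbourhood.

\smallskip
For the root there are no requirements on the cost. Near a rational point we use Move 3 with $\ell'=n_0^4$. Near an irrational point we choose a convergent $p/q$ that satisfies \eqref{eq:active} at level $n_0$ on a neighbourhood. There we take $h'=b_{n_0,q,\ell'^2}$ and $e'=\id$, with the isotopy of Move 2.

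Thus, for the root and for every node, each point of the interval $I$ has a neighbourhood on which a move is available. By compactness we can cut $I$ at finitely many rational points into intervals of length at most $|I|/2$, each contained in one such neighbourhood. These intervals carry the children. If the parent is resonant at $a$, we do not cut at $a$. In that case the child containing $a$, if there is one, is resonant, and all other children are active.

It remains to say which version of Move 1 is used. Let $\nu$ be $1$ plus the number of crooking moves between the root and the parent. We make the intervals of the children so short that the continuous function
\[
\alpha\mapsto\wid(h_\alpha,4/k(n))
\]
oscillates by less than $1/\nu$ on each of them. We use the crooking version exactly when this function is less than $1/\nu$ somewhere on the interval of the child. In that case it is less than $2/\nu$ on the whole interval. By Proposition~\ref{prop:step}(d) and Lemma~\ref{lem:crook}, $h'$ is then a $2/\nu$-crooked chart.

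This completes the construction of the tree. From now on, constants may depend on it.

\begin{lem}\label{lem:est}
At every active node, $\log\|e\|_r\le C_r\ell^{4/3}$ and $\log\|h\|_r\le C_r\ell^2$. Every move from a node satisfies $\cost_r\le C_r\exp(-\frac12\ell^{3/2})$.
\end{lem}

\begin{proof}
There are finitely many nodes of each depth, and their intervals are compact. So for fixed $r$ we need only consider large depths. By \eqref{eq:norms} and Lemma~\ref{lem:b}(i), every active node satisfies
\[
\log\|h\|_r\le C_r(\log\|e\|_r+\ell^2).
\]
Let $m_n$ be the supremum of $\ell^{-4/3}\log\|e\|_r$ over the active nodes of depth $n$, with $m_n=0$ if there are none. After Move 2 we have $\log\|e'\|_r\le\ell'$ by \eqref{eq:move2}. After Move 1, Proposition~\ref{prop:step}(b) gives
\[
\log\|e'\|_r\le C_r(m_n\ell^{4/3}+\ell^2).
\]
Since $\ell'^{4/3}\ge\ell^2$ and $\ell\ge n^4$, we obtain $m_{n+1}\le C_r(m_nn^{-8/3}+1)$. Hence $(m_n)$ is bounded, which proves the first two estimates.

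For Moves 2 and 3 the bound on the cost was imposed. For Move 1 we have $h\,\partial g^\tau h^{-1}=e(b\,\partial g^\tau b^{-1})e^{-1}$. By \eqref{eq:norms} and Proposition~\ref{prop:step}(a),
\[
\cost_r\le C_r\exp\bigl(C_r\ell^{4/3}-\tfrac23\ell^{3/2}\bigr)\le C_r\exp(-\tfrac12\ell^{3/2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
We may assume that $\alpha\in[0,1]$. Choose any infinite branch of the tree whose intervals contain $\alpha$. Let $h_n$ be the corresponding maps at the parameter $\alpha$, and put $f_n=h_nR_\alpha h_n^{-1}$. By \eqref{eq:next} and Lemma~\ref{lem:est}, $f_{n+1}=\Delta_nf_n$, where $\Delta_n$ is the identity outside $h_n(B)$ and
\[
|\Delta_n-\id|_r\le C_r\exp(-n^6/2).
\]
Hence $f_n$ converges in the $C^\infty$ topology to a diffeomorphism $f$, and $f=f_n$ outside $h_n(B)$. In particular $f$ preserves $\A$, each annulus $h_n(B)$, and the set $\Lambda=\bigcap_nh_n(B)$.

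\smallskip
\emph{The set $\Lambda$ is a pseudo-circle.} We check the hypothesis of Lemma~\ref{lem:pc}. It clearly holds if the branch has infinitely many resonant nodes, or infinitely many crooking moves. Suppose that neither is the case. Then from some depth $j$ on, all moves are vertical and $\nu$ is constant. By Proposition~\ref{prop:step}(c), the maps $h_j^{-1}h_n$ preserve the first coordinate and send each vertical segment of $B$ onto nested segments, whose lengths tend to zero uniformly. So $h_n|_B$ converges uniformly to a continuous map that does not depend on $y$. Therefore $\wid(h_n,4/k(n))\to0$, and our rule eventually prescribes a crooking move. This is a contradiction.

\smallskip
\emph{Proof of (a).} Let $\lambda_n=\lambda(h_n)$, so that $\lambda_n\to\infty$. The diffeomorphism $h_nD_{\lambda_n}$ is the identity for $|y|\ge1$, and it conjugates $R_\alpha$ to $f_n$. It agrees with $h_{n+1}D_{\lambda_{n+1}}$ for $|y|\ge1/\lambda_n$. These maps therefore define a diffeomorphism
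\begin{equation}\label{eq:hinf}
h_\infty\colon\T\times(\R\setminus\{0\})\to(\T\times\R)\setminus\Lambda
\end{equation}
that conjugates $R_\alpha$ to $f$.

\smallskip
\emph{Rational $\alpha$.} An active node satisfies $0<|q\alpha-p|\le\exp(-n^4)$, which is impossible for large $n$. So all deep nodes of the branch are resonant. A resonant child of a resonant node has the same rational as its parent and contains it, so this rational is $\alpha$. Let $h$ be the map at the last node of the branch, possibly the root, that is not resonant at $\alpha$. All later maps are of the form $h\Theta_{\alpha,j}$. Thus
\begin{equation}\label{eq:ratlimit}
f=hR_\alpha h^{-1},\qquad\Lambda=h(\mathcal P_\alpha),
\end{equation}
and (b) follows.

\smallskip
\emph{Irrational $\alpha$.} We claim that there are arbitrarily deep active nodes on the branch with $\wid(h,|\beta|)$ arbitrarily small. If there are infinitely many resonant nodes, then Move 2 occurs infinitely often, because $\alpha$ is irrational. The claim then follows from \eqref{eq:move2}, since the maps $b$ preserve the first coordinate. Otherwise we take the parents of the crooking moves, for which $|\beta|\le4/k(n)$.

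Fix such a node, of large depth $n$, and let $\chi$ be the first coordinate of $h^{-1}$ on $h(B)$. Then $\chi f_n=\chi+\alpha$. For $i\ge n$, the maps $\id+\tau(\Delta_i-\id)$, $0\le\tau\le1$, are diffeomorphisms equal to the identity outside $h(B)$. So for $z\in h(B)$ the segment from $z$ to $\Delta_i(z)$ lies in $h(B)$, and $\Delta_i$ changes $\chi$ by at most $\|h\|_1|\Delta_i-\id|_0$. We now use Lemma~\ref{lem:est} and the inequality $\ell'\ge\ell^{3/2}$. The maps $\Delta_i$ with $i>n$ together change $\chi$ by at most $C\exp(C\ell^2-\frac12\ell^{9/4})$. The map $\Delta_n$ changes $\chi$ by at most $2/N$ after Move 1, and by at most $\exp(C\ell^2-\ell^3)$ after Move 3. Consequently, for large $n$,
\begin{equation}\label{eq:almost}
|\chi f-\chi-\alpha|\le|\beta|^6\qquad\text{on }\Lambda .
\end{equation}
This also holds for the natural lifts. The lift of $\chi$ differs from the first coordinate by a bounded function, so letting $n\to\infty$ proves (b).

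Let $z\in\Lambda$ and $m=\lceil1/|\beta|\rceil$. By \eqref{eq:almost} and $q\le|\beta|^{-3}$,
\[
\dist\bigl(\chi(f^{qi}z),\,\chi(z)+i\beta\bigr)\le|\beta|^2\qquad(0\le i<m).
\]
The points $\chi(z)+i\beta$ go once around the circle in steps of length $|\beta|$. So the orbit of $z$ is $\wid(h,|\beta|)$-dense in $\Lambda$, and $f|_\Lambda$ is minimal. Moreover, for a continuous function $\varphi$ on $B$, a comparison with Riemann sums gives
\[
\sup_{z\in\Lambda}\Bigl|\frac1m\sum_{i=0}^{m-1}\varphi(f^{qi}z)-\int_\T\varphi(h(x,0))\,dx\Bigr|\longrightarrow0
\]
along our nodes. Integrating in $z$, we see that all invariant probability measures on $\Lambda$ give $\varphi$ the same integral. This proves (c).
\end{proof}

\section{Family of smooth attractors with all prime ends rotation numbers}\label{sec:family}

The construction above is continuous in $\alpha$ except at the rational points where an interval was cut. At each such point we insert a path of periodic diffeomorphisms.

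Assign a compact interval $T_\vv\subset[0,1]$ to each vertex $\vv$ of the tree as follows. The root receives $[0,1]$. If $\vv$ has $c$ children, then $c\ge2$, and we divide $T_\vv$ into $2c-1$ equal closed intervals. The first, third, and so on are given to the children in their natural order. The others are called \emph{gaps}.

A parameter $t$ that is not in the interior of a gap determines a branch. Let $\alpha(t)$ be the common point of the intervals $I$ along this branch, and let $f_t$ and $\Lambda_t$ be as constructed in Section~\ref{sec:single}. We also define a height function. Let $\upsilon_t$ be the absolute value of the second coordinate of the inverse of \eqref{eq:hinf}, and put $\upsilon_t=0$ on $\Lambda_t$. This function is continuous and $f_t$-invariant, and $h_n(B)=\{\upsilon_t\le1/\lambda_n\}$. Outside $\Lambda_t$ it is smooth and has no critical points.

Now consider a gap $[t_-,t_+]$ between two children of $\vv$, whose intervals have the common endpoint $a$. Then $\alpha(t_\pm)=a$. Let $\ww_\pm$ be the last vertex on the branch of $t_\pm$ that is not resonant at $a$. The vertex $\vv$ is not resonant at $a$, because its interval was cut there. So $\ww_\pm$ is $\vv$ or a descendant of $\vv$.

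Evaluate at $\alpha=a$ the isotopies of the finitely many moves from $\vv$ to $\ww_-$ and from $\vv$ to $\ww_+$. Concatenating them gives a continuous path $\{h_t\}_{t\in[t_-,t_+]}$ in $\Sg$, which goes from the map of $\ww_-$ back to that of $\vv$ and then on to that of $\ww_+$. On the gap we put
\[
\alpha(t)=a,\qquad f_t=h_tR_ah_t^{-1},\qquad\Lambda_t=h_t(\mathcal P_a).
\]
We define $\upsilon_t$ as before, from the sequence $(h_t\Theta_{a,j})_j$. By \eqref{eq:ratlimit}, these definitions agree with the earlier ones at $t_\pm$. The function $\alpha(t)$ is non-decreasing and onto $[0,1]$, so it is continuous.

\begin{lem}\label{lem:cont}
The map $t\mapsto f_t$ is continuous in the $C^\infty$ topology, and $t\mapsto\Lambda_t$ is continuous in the Hausdorff metric. On the open set $\{(t,z):z\notin\Lambda_t\}$, the function $\upsilon_t(z)$ and all its derivatives in $z$ are continuous in $(t,z)$.
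\end{lem}

\begin{proof}
On each closed gap the assertions follow from the formulas. It remains to prove continuity at a point $t_0$ from a side on which $T_\vv$ contains a one-sided neighbourhood of $t_0$, for every $\vv$ on the branch of $t_0$.

Let $\vv$ be such a node, of depth $n$. For $t\in T_\vv$ write $h^t$ for the map of $\vv$ at the parameter $\alpha(t)$. It depends continuously on $t$. Whether or not $t$ lies in a gap, $f_t$ is obtained from $h^tR_{\alpha(t)}(h^t)^{-1}$ by finitely or infinitely many moves of successive depths $n,n+1,\dots$. The last of them may be only partly performed, but the cost covers the whole isotopy. By Lemma~\ref{lem:est}, all these maps are uniformly bounded in each $C^r$ norm, and
\[
\sup_{t\in T_\vv}\bigl|f_t-h^tR_{\alpha(t)}(h^t)^{-1}\bigr|_r\longrightarrow0\qquad\text{as }n\to\infty .
\]
This proves the continuity of $f_t$.

Next, $\Lambda_t\subset h^t(B)$ for $t\in T_\vv$. Since $\Lambda_t$ separates the ends of the cylinder, it meets every arc $h^t(\{x\}\times[-1,1])$. So its Hausdorff distance from $h^t(B)$ is at most $\wid(h^t,0)$. We can choose $\vv$ to make this quantity arbitrarily small at $t_0$, and then it is also small near $t_0$. This proves the continuity of $\Lambda_t$.

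Finally, outside $h^t(B)$ the function $\upsilon_t$ is the absolute value of the second coordinate of $(h^t)^{-1}$, divided by $\lambda(h^t)$. Every point outside $\Lambda_{t_0}$ lies outside $h^{t_0}(B)$ for a suitable $\vv$. This gives the last assertion.
\end{proof}

To identify the prime ends rotation numbers we use the following result. The two circles of prime ends are oriented in the same way as $\T$.

\begin{thm}[Matsumoto \cite{Matsumoto}]\label{thm:Mats}
Let $F$ be a homeomorphism of $\A$ isotopic to the identity, and let $X\subset\Int\A$ be an invariant continuum that separates $\A$ into an upper and a lower domain. Fix a lift of $F$. Then both prime ends rotation numbers of $X$ belong to the set of rotation numbers of the invariant probability measures on $X$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
As in Handel's example, we add a drift towards the pseudo-circle that is flat along it. The set
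\[
\mathcal O=\{(t,z):z\in\Int\A\setminus\Lambda_t\}
\]
is open in $[0,1]\times\A$. Choose smooth functions $\varsigma_i\ge0$ with compact supports in $\mathcal O$ whose positivity sets cover $\mathcal O$. By Lemma~\ref{lem:cont}, there are numbers $0<\eps_i\le2^{-i}$ with
\[
\eps_i\sup_t|\varsigma_i(t,\cdot)\nabla\upsilon_t|_i\le2^{-i}.
\]
Then
\[
\mathcal V_t=-\sum_i\eps_i\,\varsigma_i(t,\cdot)\nabla\upsilon_t
\]
is a continuous family of smooth vector fields on $\A$, and $\mathcal V_t$ vanishes exactly on $\Lambda_t\cup\partial\A$. Let $F_t$ be $f_t$ followed by the time-one map of $\mathcal V_t$. This is a continuous family of $C^\infty$ diffeomorphisms of $\A$, and $F_t=f_t$ on $\Lambda_t$. Each $F_t$ is isotopic to the identity, since it preserves orientation and both boundary circles.

The function $\upsilon_t$ is $f_t$-invariant and decreases strictly along the non-constant orbits of $\mathcal V_t$. So $\upsilon_t\circ F_t<\upsilon_t$ wherever $0<\upsilon_t<2$. For $0<c'<c<2$, the decrease is bounded away from zero on the compact set $\{c'\le\upsilon_t\le c\}$. Hence all large iterates of $F_t$ map $\{\upsilon_t\le c\}$ into $\{\upsilon_t\le c'\}$. This proves (a).

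Item (b) is part of Lemma~\ref{lem:cont}. Every point of $\Lambda_t$ has rotation number $\alpha(t)$: on the gaps $f_t$ is conjugate to $R_{\alpha(t)}$, and elsewhere this was shown in the proof of Theorem~\ref{thm:single}. Item (c) now follows from Theorem~\ref{thm:Mats}.

If $\alpha(t)$ is irrational, then $t$ lies in no gap, so $F_t|_{\Lambda_t}$ is minimal and uniquely ergodic. By (a), every accumulation point of the empirical measures of a point of $\Int\A$ is an invariant measure on $\Lambda_t$. So these empirical measures converge to the unique such measure, which proves (d).
\end{proof}

\begin{rem}\label{rem:sharp}
Theorem~\ref{thm:family} realises all the rotation data that smoothness allows. Let $\Lambda$ be an essential pseudo-circle that is the global attractor of a $C^2$ diffeomorphism of $\A$ isotopic to the identity. If the entropy on $\Lambda$ were positive, Katok's theorem \cite{Katok} would give a periodic saddle in $\Int\A$. This saddle and its unstable manifold would lie in $\Lambda$, which contains no arc. So the entropy on $\Lambda$ is zero. Passeggi, Potrie and Sambarino \cite{PPS} proved that an attracting irreducible annular continuum with two different rotation numbers carries positive entropy. Hence the rotation set of $\Lambda$ is a single point, and by Theorem~\ref{thm:Mats} both prime ends rotation numbers equal it.
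\end{rem}

\begin{rem}
The contractions \eqref{eq:eigen} do not preserve area, and the construction makes essential use of cut-off functions. Our method therefore gives neither area-preserving nor real-analytic examples. We do not know whether a real-analytic surface diffeomorphism can have a pseudo-circle attractor with a Diophantine rotation number. We also leave open whether the family in Theorem~\ref{thm:family} can be made smooth in the parameter.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov, A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{BCJ} F. B\'eguin, S. Crovisier, T. J\"ager, \emph{A dynamical decomposition of the torus into pseudo-circles}, in: Modern Theory of Dynamical Systems, Contemp. Math. \textbf{692}, Amer. Math. Soc., 2017.

\bibitem{BGH} P. Berger, N. Gourmelon, M. Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, arXiv:2210.09064.

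\bibitem{Bing} R. H. Bing, \emph{Concerning hereditarily indecomposable continua}, Pacific J. Math. \textbf{1} (1951), 43--51.

\bibitem{BCL} J. P. Boro\'nski, J. \v Cin\v c, X.-C. Liu, \emph{Prime ends dynamics in parametrised families of rotational attractors}, J. London Math. Soc. (2) \textbf{102} (2020), 557--579.

\bibitem{BFO} J. P. Boro\'nski, M. Fory\'s-Krawiec, P. Oprocha, \emph{A note on homeo-product-minimality}, arXiv:2304.11469.

\bibitem{BO} J. P. Boro\'nski, P. Oprocha, \emph{Rotational chaos and strange attractors on the 2-torus}, Math. Z. \textbf{279} (2015), 689--702.

\bibitem{BIP} D. Burago, S. Ivanov, L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008), 221--250.

\bibitem{Cheritat} A. Ch\'eritat, \emph{Relatively compact Siegel disks with non-locally connected boundaries}, Math. Ann. \textbf{349} (2011), 529--542.

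\bibitem{CO} J. \v Cin\v c, P. Oprocha, \emph{Parameterized family of annular homeomorphisms with pseudo-circle attractors}, J. Differential Equations \textbf{407} (2024), 102--132.

\bibitem{FS} B. Fayad, M. Saprykina, \emph{Weak mixing disc and annulus diffeomorphisms with arbitrary Liouville rotation number on the boundary}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 339--364.

\bibitem{Fearnley} L. Fearnley, \emph{The pseudo-circle is unique}, Trans. Amer. Math. Soc. \textbf{149} (1970), 45--64.

\bibitem{Handel} M. Handel, \emph{A pathological area preserving $C^\infty$ diffeomorphism of the plane}, Proc. Amer. Math. Soc. \textbf{86} (1982), 163--168.

\bibitem{Herman} M. R. Herman, \emph{Construction of some curious diffeomorphisms of the Riemann sphere}, J. London Math. Soc. (2) \textbf{34} (1986), 375--384.

\bibitem{Katok} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{51} (1980), 137--173.

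\bibitem{KTT} K. Kawamura, H. M. Tuncali, E. D. Tymchatyn, \emph{Hereditarily indecomposable inverse limits of graphs}, Fund. Math. \textbf{185} (2005), 195--210.

\bibitem{LM} W. Lewis, P. Minc, \emph{Drawing the pseudo-arc}, Houston J. Math. \textbf{36} (2010), 905--934.

\bibitem{Matsumoto} S. Matsumoto, \emph{Prime end rotation numbers of invariant separating continua of annular homeomorphisms}, Proc. Amer. Math. Soc. \textbf{140} (2012), 839--845.

\bibitem{PPS} A. Passeggi, R. Potrie, M. Sambarino, \emph{Rotation intervals and entropy on attracting annular continua}, Geom. Topol. \textbf{22} (2018), 2145--2186.

\bibitem{Tsuboi} T. Tsuboi, \emph{$\Gamma_1$-structures avec une seule feuille}, Ast\'erisque \textbf{116} (1984), 222--234.

\bibitem{WYZ} J. Wang, P. Yu, Q. Zhou, \emph{Smooth mixing pseudo-rotations of the disc}, arXiv:2612.39671.

\end{thebibliography}
\end{document}
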